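# Sharp integrability of Dir-minimizing Q-valued functions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the gradient of a Dir-minimizing $Q$-valued function lies locally in weak $L^{2Q/(Q-1)}$, in every dimension and codimension, with a bound depending only on the energy. More generally, the $k$-th derivatives lie in weak $L^{2Q/(kQ-1)}$. These exponents are optimal, and the weak spaces cannot be replaced by strong ones. As an application we find the optimal range of exponents in the De Lellis–Spadaro gradient estimate for area-minimizing currents in Euclidean space.

## 1. Introduction

Let $(\mathcal A_Q,\mathcal G)$ be Almgren's space of unordered $Q$-tuples of points of $\mathbb R^n$. A *minimizer* is a map $u=\sum_i[\![u_i]\!]\in W^{1,2}(\Omega,\mathcal A_Q)$, $\Omega\subset\mathbb R^m$, which minimizes $\operatorname{Dir}(u,\Omega)=\int_\Omega|Du|^2$ for its boundary values. Outside a closed singular set of dimension at most $m-2$, a minimizer is locally a sum of $Q$ harmonic sheets [1, 5]. Hence $|D^ku|^2=\sum_i|D^ku_i|^2$ is defined almost everywhere.

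### Previous results

De Lellis and Spadaro [6] and Spadaro [15] proved that $|Du|\in L^q_{\rm loc}$ for some non-explicit $q=q(m,n,Q)>2$. For $m=2$, where singularities are isolated, Spadaro [15] obtained the optimal range $q<2Q/(Q-1)$. To my knowledge these are still the best integrability results for general $Q$.

Later work describes the singular set. It is countably $(m-2)$-rectifiable [4, 9]. The singular points of full multiplicity $Q$ have Minkowski dimension at most $m-2$ [7], and locally finite $(m-2)$-dimensional Minkowski content [4]. Hölder continuity, with a non-explicit exponent, was recently extended to stationary maps [10].

For $Q=2$, every singular point has full multiplicity and frequency at least $1/2$. So [4] implies $|Du|\in L^{4,\infty}_{\rm loc}$, with a bound depending on the frequency, and I regard this case as implicit in the literature. For $Q\ge3$ and $m\ge 3$ that argument is unavailable: the Minkowski bound does not cover singular points of lower multiplicity, and the Hölder exponent $1/Q$ is not known.

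### New results

Throughout, $m\ge2$, $n\ge1$, $Q\ge2$ and
$$p_k=p_k(Q)=\frac{2Q}{kQ-1}.$$

**Theorem 1.** For every $k\ge1$ there is $C=C(m,n,Q,k)$ such that every minimizer $u$ on $B_2\subset\mathbb R^m$ satisfies
$$|\{x\in B_1:|D^ku(x)|>\lambda\}|\le C\lambda^{-p_k}\operatorname{Dir}(u,B_2)^{p_k/2}\qquad\text{for all }\lambda>0.$$
In particular, $|Du|\in L^q_{\rm loc}$ for every $q<2Q/(Q-1)$.

**Corollary 2.** For such $u$, with $C=C(m,n,Q)$:

(a) $\int_A|Du|^2\le C|A|^{1/Q}\operatorname{Dir}(u,B_2)$ for every measurable $A\subset B_1$.

(b) The $Q$-valued map $Du=\sum_i[\![Du_i]\!]$ belongs to $W^{1,q}(B_1)$ for $1\le q<2Q/(2Q-1)$.

(c) $\int_{B_{1/2}}\mathcal G(Du(x+e),Du(x))^2\,dx\le C|e|^{2/Q}\operatorname{Dir}(u,B_2)$ for $|e|<1/2$.

These results are sharp for all $m$, all $Q$ and all $n\ge2$. Indeed, $u(z,y)=\sum_{\zeta^Q=z}[\![\zeta]\!]$ is a local minimizer on $\mathbb C\times\mathbb R^{m-2}$ by [1, 15], and $|D^ku|=c_k|z|^{1/Q-k}$ with $c_k>0$. Thus $|D^ku|^{p_k}$ is a multiple of $|z|^{-2}$, which is not locally integrable. The same map shows that the exponents in Corollary 2 are optimal.

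For the application, let $T$ be an integral $m$-current in $\mathbb R^{m+n}$ with bounded support. Assume that in the cylinder $B_4\times\mathbb R^n$ it is area-minimizing, has no boundary, and projects to $Q[\![B_4]\!]$. Its excess measure, excess density and excess are
$$\mathbf e(A)=\|T\|(A\times\mathbb R^n)-Q|A|,\qquad \mathbf d(x)=\limsup_{r\to0}\frac{\mathbf e(B_r(x))}{|B_r|},\qquad \mathbf E=\frac{\mathbf e(B_4)}{|B_4|}.$$

**Theorem 3.** For every $1\le q<Q/(Q-1)$,
$$\int_{B_2\cap\{\mathbf d\le1\}}\mathbf d^{\,q}\le C(m,n,Q,q)\,\mathbf E^q.$$
If $n\ge2$, this fails for $q=Q/(Q-1)$, even for arbitrarily small $\mathbf E$.

In [6] this estimate is proved for one non-explicit $q>1$, also in Riemannian ambient spaces.

### Method

We use frequency pinching as in De Lellis–Marchese–Spadaro–Valtorta [4], and covering arguments in the manner of Cheeger–Naber [3] and Naber–Valtorta [12]. There are two new steps.

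First, where $u$ is nearly homogeneous about $m-1$ independent points, its frequency can fall below $1/Q$ only by an amount *linear* in the pinching (Proposition 9). Second, we sum these deficits over all scales to obtain a packing estimate weighted by the size of $u$ (Proposition 12). Theorem 1 then follows by induction on $Q$. We neither use nor prove Hölder continuity with exponent $1/Q$ for $Q\ge3$.

## 2. Preliminaries

We prove Theorem 1 for $m\ge3$. The case $m=2$ follows by adding a dummy variable, which preserves minimality by slicing, and then scaling and covering. Fix $k$ and put
$$\alpha=1/Q,\qquad d=m-2,\qquad p=p_k,\qquad\text{so that}\quad m-kp=d-\alpha p.$$
For a vector $e$ and a scalar $c$, write $|\partial_eu-cu|^2=\sum_i|Du_i\,e-cu_i|^2$.

A minimizer on a ball or on $\mathbb R^m$ is *reduced* if $\sum_iu_i=0$ and $u\not\equiv Q[\![0]\!]$. A *zero* is a point where $u=Q[\![0]\!]$. A *cone* is a reduced local minimizer on the whole space that is homogeneous of positive degree. For reduced $u$, set
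$$h(x,r)^2=\frac1{|\partial B_r|}\int_{\partial B_r(x)}|u|^2,\qquad I(x,r)=\frac{r\operatorname{Dir}(u,B_r(x))}{\int_{\partial B_r(x)}|u|^2}.$$

We use the following facts from [5].

**(F1)** (Theorems 0.9, 0.11, 3.9, Proposition 3.22, Lemma 3.23.) For some $\gamma_0>0$, the interior $C^{0,\gamma_0}$ seminorm of a minimizer is bounded by a constant times the square root of its energy. The average $Q^{-1}\sum_i u_i$ is harmonic, and subtracting it from each sheet gives a minimizer. The zero set of a reduced minimizer has dimension at most $m-2$.

**(F2)** (Sections 3.1 and 3.4.) For compactly supported Lipschitz vector fields $X$,
$$\int|Du|^2\operatorname{div}X=2\int\sum_{i,j,l}\partial_ju_i\cdot\partial_lu_i\,\partial_jX^l.\tag{1}$$
The functions $h$ and $I$ are locally absolutely continuous and nondecreasing in $r$, and $\partial_r\log h=I/r$. For a.e. $r$, with $I=I(x,r)$ and integration variable $y$,
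$$\int_{\partial B_r(x)}|\partial_{y-x}u-Iu|^2=\int_{\partial B_r(x)}\big(|\partial_{y-x}u|^2-I^2|u|^2\big)=\frac r2\,\partial_rI\int_{\partial B_r(x)}|u|^2.\tag{2}$$
In particular $|u|^2$ is subharmonic. If $I(x,\cdot)\equiv\beta$ on $(0,r)$, then $u$ is $\beta$-homogeneous about $x$ in $B_r(x)$.

**(F3)** (Proposition 3.20.) A weak $W^{1,2}$ limit of minimizers is locally minimizing, and the energies converge on compactly contained balls.

**(F4)** (Theorem 3.19, Lemma 3.24 and its proof.) At a zero $x$, a reduced minimizer has a tangent map, which is a cone of degree $I(x,0+)$. A tangent map to a cone at a zero $y\neq0$ is invariant under translations along $y$. A cone invariant along a subspace $V$ restricts to a cone on $V^\perp$.

**(F5)** (Proposition 5.1.) A cone on $\mathbb R^2=\mathbb C$ has degree at least $\alpha$. If its degree is $\alpha$, it equals $\sum_{\zeta^Q=z}[\![L\zeta]\!]$ for an injective real-linear map $L:\mathbb C\to\mathbb R^n$.

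**Lemma 4.**

(a) If a cone is invariant along $V$, then $\dim V\le d$. If $\dim V=d$, its zero set is $V$ and its degree is at least $\alpha$.

(b) There is $\gamma\in(0,\alpha)$ such that every cone has degree greater than $\gamma$ and
$$\kappa:=1-p(\alpha-\gamma)>0.$$

*Proof.* (a) The cone vanishes on $V$. If $\dim V>d$, or if $\dim V=d$ and there is a zero outside $V$, the zero set has dimension at least $m-1$. This contradicts (F1). The degree bound follows from (F4) and (F5).

(b) If $Q\ge3$, then $p\alpha\le1$. Every cone has degree at least $\gamma_0$, so $\gamma=\frac12\min\{\gamma_0,\alpha\}$ works.

If $Q=2$, then $p\le4$. So $\gamma=1/3$ works once we show that every cone $\varphi$ has degree $\beta\ge1/2$. We use dimension reduction, as in [14]. The case $m=2$ is (F5), so let $m\ge3$.

If $0$ is the only zero, simple connectivity of $\mathbb R^m\setminus\{0\}$ gives $\varphi=[\![v]\!]+[\![-v]\!]$ with $v$ harmonic there. The singularity at $0$ is removable, so $\beta\ge1$. If there is a zero $y\ne0$, then
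$$I_\varphi(y,0+)\le\lim_{r\to\infty}I_\varphi(y,r)=\lim_{r\to\infty}I_\varphi(y/r,1)=\beta.$$
By (F4) and induction on $m$, the left side is at least $1/2$. ∎

## 3. Frequency pinching

In Sections 3 and 4 we assume:

> **(H)** $u$ is a reduced minimizer on $B_{200}$, and $I(x,100)\le\Lambda$ for all $x\in B_1$.

Constants may depend on $m,n,Q,k,\Lambda$. Subscripts such as $C_\theta$ show further dependence. Base points lie in $B_1$ and scales $s$ lie in $(0,1]$.

By (F2), $h(x,100s)\le100^\Lambda h(x,s)$. By subharmonicity, the rescalings
$$u_{x,s}(\xi)=u(x+s\xi)/h(x,s)$$
are therefore uniformly bounded on $B_{50}$, with uniformly bounded energy. In particular,
$$h(y,s)\le Ch(x,s)\qquad\text{if }|x-y|\le4s.\tag{3}$$
By (F1) and (F3), any sequence of rescalings of maps satisfying (H) has a subsequence converging uniformly on $B_{20}$ to a reduced minimizer. The frequencies converge on balls compactly contained in $B_{20}$, also when the centers vary and converge.

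**Lemma 5 (splitting).** There is $\sigma\in(0,\frac12)$ such that, if $I(x,s)\le\gamma$, then on $B_{2\sigma s}(x)$ the map $u$ is a sum of two minimizers, each with fewer than $Q$ values.

*Proof.* We have $|u_{x,s}(0)|\ge c>0$. Otherwise some limit of rescalings would have a zero of frequency at most $\gamma$, contradicting (F4) and Lemma 4(b).

The values of $u_{x,s}(0)$ sum to zero, so they can be divided into two nonempty groups at distance at least $cQ^{-3/2}$. The uniform Hölder bound keeps the groups apart on a fixed ball $B_{2\sigma}$. Each group is minimizing because the energy is additive. ∎

Define the *pinching*
$$W(x,s)=\frac1{10s}\int_0^{10s}\big(I(x,10s)-I(x,\tau)\big)\,d\tau=\frac1{10s}\int_0^{10s}\tau\,\partial_\tau I(x,\tau)\,d\tau.$$
Then $I(x,10s)-I(x,s)\le10W(x,s)$, and hence
$$\int_0^{10}|I(x,\tau s)-I(x,s)|^2\,d\tau\le110\Lambda W(x,s).$$
Integrating (2) in the radius gives, for $v=u_{x,s}$ and $a=I(x,s)$,
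$$\int_{B_{10}}|\partial_\xi v-av|^2\,d\xi\le CW(x,s),\tag{4}$$
$$\int_{B_1}|\partial_\xi v|^2\,d\xi\le a^2\int_{B_1}|v|^2+CW(x,s).\tag{5}$$
Here $\partial_\xi v$ is the derivative at $\xi$ in the direction $\xi$.

The next three lemmas are variants of results in [4]. We prove them in the form we need.

**Lemma 6.** If $|x-y|\le4s$, $v=u_{x,s}$ and $e=(y-x)/s$, then
$$\int_{B_5}|\partial_ev|^2\le C\big(W(x,s)+W(y,s)\big).$$

*Proof.* Put $\varepsilon^2=W(x,s)+W(y,s)$, $a=I(x,s)$ and $c=I(x,s)-I(y,s)$. Apply (4) at $x$ and at $y$, use (3), and subtract. This gives
$$\|\partial_ev-cv\|_{L^2(B_5)}\le C\varepsilon.$$
It remains to show $|c|\le C\varepsilon$.

Let $f=|v|^2$, $L_1=\xi\cdot\nabla-2a$ and $L_2=e\cdot\nabla-2c$. By Cauchy–Schwarz, $L_1f$ and $L_2f$ have $L^1(B_5)$ norm at most $C\varepsilon$. Since $L_2L_1-L_1L_2=e\cdot\nabla$, we have in distributions
$$2cf=L_2(L_1f)-L_1(L_2f)-L_2f.$$
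Test with a fixed nonnegative $\chi\in C_c^\infty(B_5)$ equal to $1$ on $B_2$. The right side is at most $C\varepsilon$ in absolute value, and $\int\chi f\ge|B_2\setminus B_1|$. Hence $|c|\le C\varepsilon$. ∎

Call $x_0,\dots,x_d$ *$(\theta,s)$-independent* if, for each $i\ge1$, we have $|x_i-x_0|\le4s$ and $x_i$ has distance at least $\theta s$ from the affine span of $x_0,\dots,x_{i-1}$. For such points let $V=\operatorname{span}\{x_i-x_0\}$, and let $D_V$ be the derivative along $V$. Lemma 6 gives
$$\int_{B_5}|D_Vu_{x_0,s}|^2\le C_\theta\sum_{i=0}^dW(x_i,s).\tag{6}$$

We will use the following observation three times.

> **(L)** Suppose rescalings $v_j$, taken at $(x_j,s_j)$, converge, with $I(x_j,s_j)\ge\gamma$ and $W(x_j,s_j)\to0$. Then the limit agrees on $B_{10}$ with a cone of degree $\lim I(x_j,s_j)$. If also $e_j\to e$ and $\int_{B_5}|\partial_{e_j}v_j|^2\to0$, this cone is invariant along $e$.

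The first assertion holds because the limit has constant frequency on $(0,10)$. For the second, pass to the limit, for small $\tau$, in
$$\int_{B_4}\mathcal G\big(v_j(\xi+\tau e_j),v_j(\xi)\big)^2\,d\xi\le\tau^2\int_{B_5}|\partial_{e_j}v_j|^2,$$
and use homogeneity.

**Lemma 7.** Let $Y\subset B_1$ be finite, with diameter at most $4s$ and $I(y,s)\ge\gamma$ on $Y$. There is an affine $d$-plane $\Pi$ such that
$$\operatorname{dist}(y,\Pi)^2\le Cs^2W(y,s)\qquad\text{for all }y\in Y.$$

*Proof.* Let $x$ minimize $W(\cdot,s)$ on $Y$, and consider the quadratic form $e\mapsto\int_{B_5}|\partial_eu_{x,s}|^2$. There is $c>0$ such that, if $W(x,s)\le c$, its two largest eigenvalues are at least $c$. Otherwise (L) would give a cone invariant along a hyperplane, contrary to Lemma 4(a).

If $W(x,s)\le c$, let $\Pi$ pass through $x$, parallel to the eigenvectors of the $d$ smallest eigenvalues. Then apply Lemma 6 and $W(x,s)\le W(y,s)$. If $W(x,s)>c$, any $d$-plane through $x$ works. ∎

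**Lemma 8.** Given $\theta,\delta\in(0,1)$, the following holds for all sufficiently small $\eta>0$. Let $x_0,\dots,x_d$ be $(\theta,s)$-independent, with $I(x_0,s)\ge\gamma$ and, for some $E$,
$$E-\eta\le I(x_i,\eta s)\le I(x_i,10s)\le E\qquad(0\le i\le d).$$
If $|y-x_0|\le4s$ and $I(y,\eta s)\ge\gamma$, then $I(y,\delta s)\ge\max\{E,\alpha\}-\delta$.

*Proof.* Take counterexamples with $\eta\to0$, so that $W(x_i,s)\le C\eta\to0$. By (6) and (L), a subsequence of the maps $u_{x_0,s}$ converges on $B_{10}$ to a cone $\varphi$ of degree $\beta=\lim E$, invariant along a $d$-dimensional subspace $V$. Lemma 4(a) gives $\beta\ge\alpha$.

We may assume $(y-x_0)/s\to\bar y$. Then $I_\varphi(\bar y,\tau)\ge\gamma$ for all $\tau\in(0,1)$, so $\bar y$ is a zero of $\varphi$. By Lemma 4(a), $\bar y\in V$. Hence
$$I(y,\delta s)\to I_\varphi(\bar y,\delta)=\beta=\lim\max\{E,\alpha\},$$
a contradiction. ∎

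The next estimate is the key to the endpoint exponent. It matters that the right side is linear in $W$, because $W$ is summable over scales and its square root need not be.

**Proposition 9.** If $x_0,\dots,x_d$ are $(\theta,s)$-independent and $I(x_0,s)\ge\gamma$, then
$$\alpha-I(x_0,s)\le C_\theta\sum_{i=0}^dW(x_i,s).$$

*Proof.* Write $v=u_{x_0,s}$, $a=I(x_0,s)$ and $\varepsilon^2=\sum_iW(x_i,s)$. Suppose there is a sequence of examples with $\alpha-a_j>j\varepsilon_j^2$. Then $\varepsilon_j\to0$ and $a_j<\alpha$.

Rotate so that $V=\{0\}\times\mathbb R^d$, and use coordinates $\xi=(z,y)$ with $z=\rho e^{i\omega}$. By (6), (L), (F4) and (F5), a subsequence of the $v_j$ converges uniformly on $B_{10}$ to
$$\varphi(z,y)=\sum_{\zeta^Q=z}[\![L\zeta]\!],\qquad L\text{ injective}.$$
Let $g_0(\omega)=\varphi(e^{i\omega},0)$. Below we drop the index $j$. Constants may depend on $\theta$ and $\varphi$, but not on $j$.

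*Step 1: a stable Wirtinger inequality.* There is $\tau>0$ such that every $g\in W^{1,2}(S^1,\mathcal A_Q)$ whose values sum to zero, and with $\|\mathcal G(g,g_0)\|_{L^2}\le2\tau$, satisfies
$$\int|g'|^2\ge\alpha^2\int|g|^2.$$
Indeed, suppose a sequence of maps violating this inequality tends to $g_0$ in $L^2$. It is bounded in $W^{1,2}$, so it converges uniformly. The $Q$ values of $g_0$ are distinct and are permuted cyclically around the circle. So, far along the sequence,
$$g(\omega)=\sum_{l=0}^{Q-1}[\![\Gamma(\omega+2\pi l)]\!]$$
for a single $2\pi Q$-periodic $W^{1,2}$ curve $\Gamma$. This curve has mean zero, and Wirtinger's inequality for $\Gamma$ gives a contradiction.

It follows that, if $\|\mathcal G(g_1,g_0)\|_{L^2}\le\tau$, then *every* $g\in W^{1,2}(S^1,\mathcal A_Q)$ whose values sum to zero satisfies
$$\int\big(\alpha^2|g|^2-|g'|^2\big)\le C\int\mathcal G(g,g_1)^2.\tag{7}$$
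For if $\|\mathcal G(g,g_1)\|_{L^2}\le\tau$, the left side is nonpositive. Otherwise the triangle inequality gives $\|g\|_{L^2}\le C\|\mathcal G(g,g_1)\|_{L^2}$.

*Step 2: a lower bound for the angular energy.* For $0<\rho\le1$ and $|y|\le1$, set
$$g_{\rho,y}(\omega)=\rho^{-a}v(\rho e^{i\omega},y),\qquad G(\rho,\omega,y)=\mathcal G\big(g_{\rho,y}(\omega),g_{1,y}(\omega)\big).$$
For large $j$, all the $g_{1,y}$ are within $L^2$ distance $\tau$ of $g_0$.

For a.e. $(\omega,y)$, the function $G$ is locally absolutely continuous in $\rho\in(0,1]$, vanishes at $\rho=1$, and satisfies $|\partial_\rho G|\le\rho^{-a-1}|\rho\partial_\rho v-av|$. Hardy's inequality gives
$$\int_0^1G^2\rho^{2a+1}d\rho\le\frac1{(a+1)^2}\int_0^1|\partial_\rho G|^2\rho^{2a+3}d\rho\le\int_0^1|\rho\partial_\rho v-av|^2\rho\,d\rho.$$
Since $\rho\partial_\rho v=\partial_\xi v-\partial_{(0,y)}v$, estimates (4) and (6) bound the integral of the right side over $(\omega,y)$ by $C\varepsilon^2$.

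Apply (7) to $g_{\rho,y}$ and $g_{1,y}$, multiply by $\rho^{2a+1}$, and integrate over $\rho^2+|y|^2<1$. We obtain
$$\alpha^2\int_{B_1}|v|^2\le\int_{B_1}|\partial_\omega v|^2+C\varepsilon^2.\tag{8}$$

*Step 3: an upper bound for the angular energy.* Use (1) with $X=\frac12(1-|\xi|^2)_+\,(z,0)$, a normal dilation of the kind used by Simon [13]. With inner products summed over the sheets, this gives
$$\int_{B_1}\rho^2|Dv|^2=\int_{B_1}(1-|\xi|^2)|D_Vv|^2+2\int_{B_1}\langle\partial_\xi v,\rho\partial_\rho v\rangle.$$
We have
$$\rho^2|Dv|^2\ge|\rho\partial_\rho v|^2+|\partial_\omega v|^2,\qquad 2\langle\partial_\xi v,\rho\partial_\rho v\rangle\le|\partial_\xi v|^2+|\rho\partial_\rho v|^2.$$
Together with (5) and (6), these give
$$\int_{B_1}|\partial_\omega v|^2\le\int_{B_1}\big(|\partial_\xi v|^2+|D_Vv|^2\big)\le a^2\int_{B_1}|v|^2+C\varepsilon^2.\tag{9}$$

Finally, $\int_{B_1}|v|^2\to\int_{B_1}|\varphi|^2>0$. So (8) and (9) imply $\alpha^2-a_j^2\le C\varepsilon_j^2$, which contradicts $\alpha-a_j>j\varepsilon_j^2$ for large $j$. ∎

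## 4. A weighted packing estimate

In this section $r,s,t,\theta,\eta$ are *dyadic*, that is, they belong to $\{1,\frac12,\frac14,\dots\}$. A *pair* is $(x,r)$ with $x\in B_1$. Its *weight* is
$$w(x,r)=r^{d-\alpha p}h(x,r)^p=r^m\big(r^{-k}h(x,r)\big)^p.$$
For $r\le s$, (F2) gives
$$w(x,r)=\Big(\frac rs\Big)^d\exp\Big(p\int_r^s\big(\alpha-I(x,\tau)\big)\frac{d\tau}\tau\Big)\,w(x,s).\tag{10}$$
In particular,
$$w(x,r)\le(r/s)^{d-1+\kappa}\,w(x,s)\qquad\text{if }I(x,r)\ge\gamma.\tag{11}$$

A *packing* is a finite set $\mathcal F$ of pairs such that $I(x,r)\ge\gamma$ for each member, and $|x-x'|\ge\max\{r,r'\}$ for distinct members. We write $r_x$ for the radius of the member centered at $x$, and $w(\mathcal F)$ for the total weight.

A packing lies *below* a pair $(z,s)$ if all its members satisfy $|x-z|<2s$ and $r_x\le s$. Its *depth* is then $\log_2(s/\min r_x)$.

A set is *$(\theta,s)$-thin* if it lies within distance $\theta s$ of an affine $(d-1)$-plane. If $Y$ is not thin and lies within distance $4s$ of $x_0$, we can choose $x_1,\dots,x_d\in Y$ successively so that $x_0,\dots,x_d$ are $(\theta,s)$-independent.

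We use two elementary operations.

**Selection.** Any finite set of pairs satisfying $I(x,r)\ge\gamma$ contains a packing such that each original pair $(x,r)$ has $|x-x'|<r'$ and $r\le r'$ for some selected $(x',r')$. To find it, go through the pairs in order of decreasing radius, keeping a pair if its center is not in a previously kept ball.

**Covering.** Let $\mathcal F$ lie below $(z,s)$. By (3) and (11), each member has weight at most $Cw(z,s)$. At most $C\theta^{-m}$ members have radius greater than $\theta s$.

Choose a maximal $\theta s$-separated set $\{y_i\}$ among the centers of the other members. This distributes those members among at most $C\theta^{-m}$ packings, lying below the pairs $(y_i,\theta s)$. By (3) and (11),
$$w(y_i,\theta s)\le C\theta^{d-1+\kappa}w(z,s).$$
If those centers form a $(\theta,s)$-thin set, there are at most $C\theta^{1-d}$ points $y_i$, and so
$$\sum_iw(y_i,\theta s)\le C\theta^\kappa w(z,s).\tag{12}$$

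### Pinched packings

For $\delta\in(0,1)$, a packing below $(z,s)$ is *$\delta$-pinched* if every member satisfies
$$I(x,10s)-I(x,\delta r_x)\le\delta,\qquad I(x,r_x)\ge\alpha-\delta.$$
A subfamily lying below $(y,t)$, with $t\le s$, is then $\delta$-pinched below $(y,t)$. The second formula for $W$ gives, for each member,
$$\sum_{r_x\le t\le s}W(x,t)\le2\int_0^{10s}\min\{1,\tau/r_x\}\,\partial_\tau I(x,\tau)\,d\tau\le2\delta\Lambda+2\delta.\tag{13}$$

We need the discrete Reifenberg theorem of Naber and Valtorta [12, Theorem 3.4]; see also [11, Theorem 1.1]. Applied to the disjoint balls $B_{r_x/2}(x)$ and rescaled, it reads as follows.

> **(R)** There are $\delta_R,C_R>0$, depending only on $m$, with this property. Let $\mathcal F$ lie below $(z,s)$, let $\mu$ give mass $r_x^d$ to each center $x$, and put
> $$\mathcal D(x,\tau)=\tau^{-d-2}\inf_\Pi\int_{B_\tau(x)}\operatorname{dist}(\cdot,\Pi)^2\,d\mu,$$
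> where $\Pi$ ranges over affine $d$-planes. If
> $$\int_{B_\varrho(y)}\int_0^\varrho\mathcal D(x,\tau)\,\frac{d\tau}\tau\,d\mu(x)\le\delta_R\varrho^d$$
> for all $y\in\mathbb R^m$ and $\varrho\le4s$, then $\mu(\mathbb R^m)\le C_Rs^d$.

**Lemma 10.** If $\delta$ is sufficiently small, every $\delta$-pinched packing below $(z,s)$ satisfies $\sum r_x^d\le C_Rs^d$.

*Proof.* We use induction on the depth. Let $\mu_t$ be the part of $\mu$ carried by members of radius at most $t$. For all $t\le s$ and $y\in\mathbb R^m$,
$$\mu_t(B_{8t}(y))\le Ct^d.\tag{14}$$
Indeed, boundedly many of the members concerned have radius $t$. The others, if any, form boundedly many packings below pairs of radius $t/2$, and these have smaller depth.

For $0<\tau\le4s$, let $t=t(\tau)$ be the largest dyadic number with $t<\tau$ and $t\le s$. Then $\tau\le4t$, and either $\tau\le2t$ or $t=s$. So for each center $x$, the set $Y$ of centers in $B_\tau(x)$ has diameter at most $4t$.

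If $Y=\{x\}$, then $\mathcal D(x,\tau)=0$. Otherwise all members centered in $Y$ have radius less than $\tau$, hence at most $t$. By Lemma 7, in both cases
$$\mathcal D(x,\tau)\le Ct^{-d}\,\mathbf 1_{\{r_x\le t\}}\int_{B_{4t}(x)}W(x',t)\,d\mu_t(x').$$
Put $t_0=t(\varrho)$. By Fubini's theorem, (14) and (13), the double integral in (R) is at most
$$C\sum_{t\le t_0}\int_{B_{8t_0}(y)}W(x',t)\,d\mu_t(x')\le C\delta\,\mu_{t_0}(B_{8t_0}(y))\le C\delta\varrho^d.$$
The constant is independent of the depth. If $C\delta\le\delta_R$, then (R) completes the induction. ∎

Next we insert the weights. By (10), this is an exponential integrability statement, in the spirit of the estimates on neck regions in [8]. We obtain it by passing to a packing of maximal weight, which automatically satisfies a lower density bound.

**Lemma 11.** There are $\delta\in(0,1)$ and $C_1\ge1$ such that every $\delta$-pinched packing $\mathcal F$ below $(z,s)$ satisfies $w(\mathcal F)\le C_1w(z,s)$.

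*Proof.* By (3), fix $C_0$ with $w(x,s)\le C_0w(z,s)$ whenever $|x-z|<2s$. Set $C_1=1+2e^pC_0C_R$. We will choose $\theta$ in terms of $C_1$, and then $\delta$. We again use induction on the depth.

Among all packings contained in the finite set
$$\{(x,t):(x,r)\in\mathcal F,\ r\le t\le s\},$$
choose one of maximal weight. It is $\delta$-pinched below $(z,s)$ and has no greater depth, so we may assume it is $\mathcal F$. Let $\nu$ give mass $w(x,r_x)$ to each center $x$. Let $\nu_t$ be the part of $\nu$ carried by members of radius at most $t$.

*Step 1: density bounds.* Let $x$ be a center and $r_x\le t\le s/2$. All members centered in $B_t(x)$ have radius at most $t$. Replacing them by the single pair $(x,t)$ gives another packing, since every remaining center $y$ satisfies $|x-y|\ge\max\{t,r_y\}$. Maximality and the induction hypothesis therefore give
$$w(x,t)\le\nu_t(B_t(x))\le C_1w(x,t).\tag{15}$$
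If $Y\subset B_t(x)$ is $(\theta,t)$-thin, then (12) and the induction hypothesis give
$$\nu_{\theta t}(Y)\le CC_1\theta^\kappa w(x,t)\le\tfrac14w(x,t).\tag{16}$$
The last inequality fixes $\theta$.

*Step 2: the frequency deficit.* For centers $x,y$, define
$$F(y,t)=W(y,t)+\delta\,\mathbf 1_{\{r_y>\theta t\}},\qquad M(x,t)=\frac1{w(x,t)}\int_{B_t(x)}F(y,t)\,d\nu_t(y).$$
We claim that, for $r_x\le t\le s/2$,
$$\alpha-I(x,t)\le C_\theta\big(W(x,t)+M(x,t)\big).\tag{17}$$
This is clear if $2M(x,t)\ge\delta$, because $I(x,t)\ge\alpha-\delta$.

Otherwise let $Y$ be the set of centers $y\in B_t(x)$ with $F(y,t)\le2M(x,t)$. All of them have $r_y\le\theta t$. Chebyshev's inequality and (15) give $\nu_{\theta t}(Y)\ge\frac12w(x,t)$. By (16), $Y$ is not thin. Choose $(\theta,t)$-independent points $x_0=x$ and $x_1,\dots,x_d\in Y$. Proposition 9 now gives (17).

*Step 3: summation.* Put
$$\Phi(x)=\sum_{r_x\le t\le s/2}\big(\alpha-I(x,t)\big)_+.$$
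For $t\le s/2$, Fubini's theorem, (3) and the upper bound in (15) give
$$\int M(x,t)\,d\nu_t(x)\le C\int F(y,t)\frac{\nu_t(B_t(y))}{w(y,t)}\,d\nu_t(y)\le CC_1\int F(y,t)\,d\nu_t(y).$$
By (13), $\sum_{r_y\le t\le s}F(y,t)\le\big(C+\log_2(1/\theta)\big)\delta$. Summing (17) therefore yields
$$\int\Phi\,d\nu\le C_\theta C_1\delta\,w(\mathcal F).$$
Choose $\delta$ so small that $C_\theta C_1\delta\le\frac12$ and Lemma 10 applies. Then the centers with $\Phi\le1$ carry at least half of the weight.

By (10) and the monotonicity of $I$, each such center satisfies
$$w(x,r_x)\le e^pC_0(r_x/s)^d\,w(z,s).$$
Lemma 10 gives $w(\mathcal F)\le2e^pC_0C_R\,w(z,s)\le C_1w(z,s)$. At depth zero we have $\Phi=0$, and only this last step is needed. ∎

### General packings

**Proposition 12.** There are a dyadic $\eta$ and a constant $C$ such that every packing whose members satisfy $I(x,\eta r_x)\ge\gamma$ has
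$$w(\mathcal F)\le Ch(0,1)^p.$$

*Proof.* Take $\delta$ and $C_1$ from Lemma 11. Choose $\theta$ with $CC_1\theta^\kappa\le\frac12$, where $C$ is the constant in (12). Then take $\eta\le\theta$ as in Lemma 8.

Fix an integer $N$. Let $P(E)$ be the supremum of $w(\mathcal F)/w(z,s)$ over all pairs $(z,s)$ and all packings $\mathcal F$ below $(z,s)$ that have at most $N$ members, each satisfying
$$I(x,\eta r_x)\ge\gamma,\qquad I(x,10s)\le E.$$
Then $P(E)\le CN<\infty$, and $P(E)=0$ for $E<\gamma$. We will prove
$$P(E)\le\tfrac12P(E)+C_\eta\big(1+P(E-\eta)\big),\tag{18}$$
with $C_\eta$ independent of $N$ and $E$. Finitely many iterations then bound $P(\Lambda)$ independently of $N$. Every packing lies below $(0,1)$, so this proves the proposition.

Let $\mathcal F$ and $(z,s)$ be as in the definition of $P(E)$, and put $E'=\max\{E,\alpha\}$. The members with $I(x,\delta r_x)\ge E'-\delta$ form a $\delta$-pinched packing, of weight at most $C_1w(z,s)$. For each other member, let $t_x$ be the largest dyadic $t\in[r_x,s]$ with $I(x,\delta t)<E'-\delta$.

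We claim that these other members can be covered by subfamilies $\mathcal F_j\subset\mathcal F$, lying below pairs $(z_j,t_j)$ with $t_j\le s$, such that:

- $\sum_jw(z_j,t_j)\le C_1w(z,s)$;
- each $\mathcal F_j$ has a center $y_j$ with $I(y_j,\delta t_j)<E'-\delta$.

If some $t_x$ equals $s$, use the single family $\mathcal F$ below $(z,s)$. Otherwise apply Selection to the pairs $(x,2t_x)$. By the maximality of $t_x$, the resulting packing $\{(z_j,2t_j)\}$ is $\delta$-pinched below $(z,s)$. Let $\mathcal F_j$ consist of the members of $\mathcal F$ with $|x-z_j|<2t_j$ and $r_x\le t_j$, and take $y_j=z_j$. Lemma 11 and (11) give the claim.

Divide each $\mathcal F_j$ into three parts.

1. *Members with $r_x>\eta t_j/16$.* By Covering, their weight is at most $C_\eta w(z_j,t_j)$.

2. *Other members with $I(x,\eta t_j)\le E-\eta$.* Apply Covering at radius $\eta t_j/16$. Ten times this radius is less than $\eta t_j$, so their weight is at most $C_\eta P(E-\eta)\,w(z_j,t_j)$.

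3. *The remaining members.* Their centers form a $(\theta,t_j)$-thin set. Otherwise we could choose independent points among them, and Lemma 8 would give $I(y_j,\delta t_j)\ge E'-\delta$. Their radii are at most $\theta t_j$, so by (12) their weight is at most $C\theta^\kappa P(E)\,w(z_j,t_j)$.

Summing over $j$ proves (18). ∎

## 5. Proofs of Theorem 1 and Corollary 2

We use induction on $Q$. Put $q=p_k(Q-1)$ if $Q\ge3$, and $q=p+1$ if $Q=2$. In both cases $q>p$. Every minimizer $v$ on $B_{2r}(x)$ with fewer than $Q$ values satisfies
$$|\{|D^kv|>\lambda\}\cap B_r(x)|\le Cr^m\min\Big\{1,\Big(\frac{r^{1-k-m/2}\operatorname{Dir}(v,B_{2r}(x))^{1/2}}\lambda\Big)^q\Big\}.\tag{19}$$
For single-valued $v$ this follows from the interior estimates for harmonic functions. Otherwise it follows from the rescaled induction hypothesis and the trivial bound $|B_r|$, because $p_k(\cdot)$ is decreasing.

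### Step 1: maps satisfying (H)

Put $\mathcal E=\operatorname{Dir}(u,B_2)^{1/2}$. If $x\in B_1$ is not a zero, then $h(x,0+)>0$, and so $I(x,0+)=0$. Let $\rho_x$ be the largest dyadic $\rho\le\eta/2$ with $I(x,\rho)<\gamma$. Set
$$g_x=\rho_x^{1-k-m/2}\operatorname{Dir}(u,B_{\rho_x}(x))^{1/2}\le C\rho_x^{-k}h(x,\rho_x).$$
Lemma 5 and (19) give
$$|\{|D^ku|>\lambda\}\cap B_{\sigma\rho_x}(x)|\le C\rho_x^m\min\{1,(g_x/\lambda)^q\}.\tag{20}$$

Let $K\subset B_1$ be a compact set containing no zero. By compactness and Vitali's lemma, $K$ is covered by finitely many balls $B_{\sigma\rho_j}(x_j)$ such that the balls $B_{\sigma\rho_j/3}(x_j)$ are disjoint. Here $\rho_j=\rho_{x_j}$, and we write $g_j=g_{x_j}$. We claim that
$$\sum_{g_j>\tau}\rho_j^m\le C\tau^{-p}\mathcal E^p\qquad\text{for all }\tau>0.\tag{21}$$

Boundedly many indices have $\rho_j=\eta/2$, and for them $g_j\le C\mathcal E$. Their contribution satisfies (21).

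For the other indices put $r_j=2\rho_j/\eta$, so that $I(x_j,\eta r_j)\ge\gamma$. If there is any such index, then $I(x_j,1)\ge\gamma$, and hence
$$h(0,1)\le Ch(x_j,1)\le C\mathcal E.$$
Apply Selection to those pairs $(x_j,r_j)$ with $g_j>\tau$, obtaining a packing $\mathcal F$. Each of the corresponding disjoint balls $B_{\sigma\rho_j/3}(x_j)$ lies in $B_{2r_i}(x_i)$ for a selected $i$. Also $\tau<g_i\le Cr_i^{-k}h(x_i,r_i)$. The contribution of these indices is therefore at most
$$C\sum_{\mathcal F}r_i^m\le C\tau^{-p}w(\mathcal F)\le C\tau^{-p}\mathcal E^p,$$
by Proposition 12. This proves (21).

Since $q>p$, estimates (20) and (21) give
$$|\{|D^ku|>\lambda\}\cap K|\le C\lambda^{-q}\int_0^\lambda\tau^{q-1}\sum_{g_j>\tau}\rho_j^m\,d\tau\le C\lambda^{-p}\mathcal E^p.$$
The zero set is null. So Theorem 1 holds under (H), with a constant depending on $\Lambda$.

### Step 2: removing the frequency bound

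Let $u$ be reduced on $B_2$, normalized by $\operatorname{Dir}(u,B_2)=1$. Put $s_l=200^{-l}$ and $M=4\cdot200^{2k-2+m}$. For $x\in B_1$, let $l(x)$ be the least $l\ge1$, if there is one, such that
$$\operatorname{Dir}(u,B_{s_{l-1}}(x))\le M\operatorname{Dir}(u,B_{s_l}(x)).$$
If there is none and $x$ is a regular point, the interior estimates for harmonic functions give
$$|D^ku(x)|\le Cs_l^{1-k-m/2}M^{-l/2}=C2^{-l}$$
for all large $l$. Hence $D^ku(x)=0$.

Now suppose $l(x)=l$. Then $\operatorname{Dir}(u,B_{s_{l-1}}(x))\le M^{1-l}$. The map $\tilde u=u(x+s_l\,\cdot)$ on $B_{200}$ satisfies, for $y\in B_1$,
$$\operatorname{Dir}(\tilde u,B_{100}(y))\le M\operatorname{Dir}(\tilde u,B_2(y))\le CM\,h_{\tilde u}(y,100)^2.$$
The last inequality follows by integrating $\partial_r(h^2)=2\operatorname{Dir}(\tilde u,B_r(y))/|\partial B_r|$ from $2$ to $100$. Thus $\tilde u$ satisfies (H) with $\Lambda=\Lambda(m,k)$. Rescaling Step 1 gives
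$$|\{|D^ku|>\lambda\}\cap B_{s_l}(x)|\le C\lambda^{-p}s_l^m\big(s_l^{1-k-m/2}M^{(1-l)/2}\big)^p\le C\lambda^{-p}s_l^m\,2^{-lp}.$$
The set $\{x:l(x)=l\}$ is covered by $Cs_l^{-m}$ such balls. Summing over $l$ proves the theorem for reduced minimizers.

### Step 3: the average

In general write $u_i=\bar u+v_i$, where $\bar u$ is the average. Then $|Du|^2=Q|D\bar u|^2+|Dv|^2$. By (F1), $v$ is reduced or identically zero, and $\sup_{B_1}|D^k\bar u|\le C\operatorname{Dir}(u,B_2)^{1/2}$. Theorem 1 follows. ∎

### Proof of Corollary 2

Normalize $\operatorname{Dir}(u,B_2)=1$.

(a) By Theorem 1,
$$\int_A|Du|^2\le\int_0^\infty2\lambda\min\{|A|,C\lambda^{-p_1}\}\,d\lambda\le C|A|^{1-2/p_1}=C|A|^{1/Q}.$$

(b) The singular set is closed and $\mathcal H^{m-1}$-null, so almost every line in a given direction misses it. On such a line, $Du$ is locally Lipschitz with speed at most $|D^2u|$. For $q<p_2$, both $|Du|$ and $|D^2u|$ lie in $L^q(B_1)$.

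By the characterization of Sobolev functions along lines, $\mathcal G(Du,S)\in W^{1,q}(B_1)$ for every fixed $Q$-tuple of matrices $S$, with partial derivatives bounded by $|D^2u|$. This is the definition of a $Q$-valued Sobolev map in [5].

(c) Let $f(x)=\mathcal G(Du(x+e),Du(x))$ on $B_{1/2}$. Almost everywhere,
$$f(x)\le|Du|(x+e)+|Du|(x),\qquad f(x)\le|e|\int_0^1|D^2u|(x+te)\,dt.$$
Weak $L^{p_2}$ is normable because $p_2>1$. Hence Theorem 1 gives
$$|\{f>\lambda\}|\le C\min\{\lambda^{-p_1},(|e|/\lambda)^{p_2}\}.$$
Integrate against $2\lambda\,d\lambda$, splitting at $\lambda=|e|^{\alpha-1}$. Since $p_2<2<p_1$ and $(1-\alpha)p_1=(2-\alpha)p_2=2$, both parts are at most $C|e|^{2\alpha}$. ∎

## 6. Proof of Theorem 3

We use two results stated in the introduction of [6], Almgren's strong approximation theorem and the harmonic approximation theorem. In Euclidean space they give the following.

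> There are $C,\gamma_1>0$, and for each $\vartheta\in(0,1)$ there is $\varepsilon>0$, with this property. If $\mathbf E<\varepsilon$, there are a Lipschitz map $f:B_1\to\mathcal A_Q$, a closed set $K\subset B_1$ over which $T$ equals the graph of $f$, and a minimizer $u$ on $B_1$, such that
> $$\operatorname{Lip}f\le C\mathbf E^{\gamma_1},\qquad |B_1\setminus K|+\big|\mathbf e(B_1)-\tfrac12\operatorname{Dir}(f,B_1)\big|\le C\mathbf E^{1+\gamma_1},$$
> $$\int_{B_1}\big(|Df|-|Du|\big)^2\le\vartheta\mathbf E.$$

In particular, $f$ and $u$ have energy at most $C\mathbf E$. Taylor expansion of the area formula gives
$$\Big|\mathbf e(A)-\frac12\int_A|Df|^2\Big|\le C\mathbf E^{1+\gamma_1}\qquad\text{for Borel }A\subset K.$$
Taking $A=K$ shows that $\mathbf e(B_1\setminus K)\le C\mathbf E^{1+\gamma_1}$. So every Borel set $A\subset B_{1/2}$ satisfies
$$\mathbf e(A)\le\int_A|Du|^2+\vartheta\mathbf E+C\mathbf E^{1+\gamma_1}.$$

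Apply Corollary 2(a), decrease $\varepsilon$, and rescale. If $B\subset B_4$ is a ball with $\mathbf e(B)<\varepsilon|B|$, and $A$ is a Borel subset of the concentric ball $\frac18B$, then
$$\mathbf e(A)\le C\Big[\big(|A|/|B|\big)^{1/Q}+\vartheta\Big]\mathbf e(B).\tag{22}$$
Here $C$ does not depend on $\vartheta$.

We conclude with a level-set iteration of Caffarelli–Peral type [2]. We may assume $\mathbf E>0$. Fix $q<q'<Q/(Q-1)$. Let $L\ge32^m$ be a large constant, and take $\vartheta=L^{-1/(Q-1)}$ with its corresponding $\varepsilon$.

Cover $B_2$ by boundedly many cubes $R_0$ of diameter $1/10$ that meet $B_2$, and fix one of them. For a dyadic subcube $R$, let $R^*$ be the concentric ball of radius $8\operatorname{diam}R$, and put $E(R)=\mathbf e(R^*)/|R^*|$. Let $U_t$ be the union of the subcubes with $E(R)>t$. Note that $E(R_0)\le t_0:=C\mathbf E$.

Suppose $t_0\le t<2^{-m}\varepsilon$, and let $R$ be a maximal cube with $E(R)>t$. Comparison with its parent gives $E(R)\le2^mt<\varepsilon$. If $R'\subset R$ and $E(R')>Lt$, then $\operatorname{diam}R'\le2L^{-1/m}\operatorname{diam}R$, so $R'^*\subset\frac18R^*$.

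By Vitali's lemma, there is a disjoint family of these balls $R'^*$ whose union $A$ satisfies $|U_{Lt}\cap R|\le5^m|A|$. Since $Lt|A|\le\mathbf e(A)$, estimate (22) gives, for $a=|A|/|R^*|$,
$$La\le C(a^{1/Q}+\vartheta).$$
By the choice of $\vartheta$, this implies $a\le CL^{-Q/(Q-1)}$. Sum over the maximal cubes $R$ and fix $L$ large. We obtain
$$|U_{Lt}|\le CL^{-Q/(Q-1)}|U_t|\le L^{-q'}|U_t|.$$

Iteration gives $|U_t|\le C(\mathbf E/t)^{q'}$ for $0<t<2^{-m}\varepsilon$; for $t\le t_0$ this bound is trivial. By monotonicity it holds for all $t\le1$, with a larger $C$. By Lebesgue differentiation, $\{\mathbf d>t\}\cap R_0\subset U_t$ up to a null set. Therefore
$$\int_{R_0\cap\{\mathbf d\le1\}}\mathbf d^{\,q}\le C\int_0^1t^{q-1}\min\{1,(\mathbf E/t)^{q'}\}\,dt\le C\mathbf E^q.$$
Summing over the cubes $R_0$ proves the estimate.

For sharpness, take the calibrated current
$$\{(z,\zeta)\in\mathbb C^2:\zeta^Q=\tau^Qz\}\times\mathbb R^{m-2},$$
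restricted to the cylinder over $B_4$. Then $\mathbf d=c\tau^2|z|^{2/Q-2}$ and $\mathbf E=c'\tau^2$, with $c,c'>0$. For $q=Q/(Q-1)$,
$$\mathbf E^{-q}\int_{B_2\cap\{\mathbf d\le1\}}\mathbf d^{\,q}=(c/c')^q\int_{B_2\cap\{\mathbf d\le1\}}|z|^{-2}\longrightarrow\infty\qquad\text{as }\tau\to0.\qquad∎$$

## References

1. F. J. Almgren, Jr., *Almgren's big regularity paper*, World Scientific, 2000.
2. L. Caffarelli, I. Peral, *On $W^{1,p}$ estimates for elliptic equations in divergence form*, Comm. Pure Appl. Math. 51 (1998).
3. J. Cheeger, A. Naber, *Quantitative stratification and the regularity of harmonic maps and minimal currents*, Comm. Pure Appl. Math. 66 (2013); arXiv:1107.3097.
4. C. De Lellis, A. Marchese, E. Spadaro, D. Valtorta, *Rectifiability and upper Minkowski bounds for singularities of harmonic Q-valued maps*, Comment. Math. Helv. 93 (2018); arXiv:1612.01813.
5. C. De Lellis, E. Spadaro, *Q-valued functions revisited*, Mem. Amer. Math. Soc. 211 (2011), no. 991.
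6. C. De Lellis, E. Spadaro, *Regularity of area minimizing currents I: gradient $L^p$ estimates*, Geom. Funct. Anal. 24 (2014); arXiv:1306.1195.
7. M. Focardi, A. Marchese, E. Spadaro, *Improved estimate of the singular set of Dir-minimizing Q-valued functions via an abstract regularity result*, J. Funct. Anal. 268 (2015); arXiv:1409.2320.
8. W. Jiang, A. Naber, *$L^2$ curvature bounds on manifolds with bounded Ricci curvature*, Ann. of Math. 193 (2021).
9. B. Krummel, N. Wickramasekera, *Fine properties of branch point singularities: Dirichlet energy minimizing multi-valued functions*, arXiv:1711.06222.
10. S. Lee, *Interior regularity for Dir-stationary multi-valued maps*, arXiv:2612.14962.
11. M. Miśkiewicz, *Discrete Reifenberg-type theorem*, Ann. Acad. Sci. Fenn. Math. 43 (2018); arXiv:1612.02461.
12. A. Naber, D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017); arXiv:1504.02043.
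13. L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993).
14. L. Simon, N. Wickramasekera, *A frequency function and singular set bounds for branched minimal immersions*, Comm. Pure Appl. Math. 69 (2016).
15. E. N. Spadaro, *Complex varieties and higher integrability of Dir-minimizing Q-valued functions*, Manuscripta Math. 132 (2010); arXiv:0910.5890.
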